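# Homological mirror symmetry for minimal Fano threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kontsevich's homological mirror symmetry conjecture for $\mathbb P^3$, the quadric, $V_5$ and $V_{22}$. For every Kähler form on the mirror K3-fibred Landau–Ginzburg model, the Fukaya–Seidel category is the derived category of a smooth member of the corresponding Fano family over the Novikov field. The main input is Hacking and Keating's mirror symmetry theorem for K3 surfaces, applied to the fibre.

## 1. Introduction

### 1.1. Overview

The mirror of a Fano variety $V$ is a Landau–Ginzburg model $w\colon Z\to\mathbb C$. Kontsevich's conjecture predicts that $D^b(V)$ is equivalent to the Fukaya–Seidel category of $w$. When $w$ is a Lefschetz fibration, that category is built from the vanishing cycles and has a full exceptional collection.

Exactly four of the seventeen families of Fano threefolds of Picard rank one have such a collection: $\mathbb P^3$, the quadric $Q$, the quintic del Pezzo threefold $V_5$, and the genus 12 threefolds $V_{22}$. They are called *minimal*, because they have the Betti numbers of $\mathbb P^3$. In brief:

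> *The conjecture holds for all four minimal families, and for every Kähler form on the Landau–Ginzburg model.*

### 1.2. Formulation of the main results

Let $\Lambda$ be the Novikov field with complex coefficients and real exponents. It is abstractly isomorphic to $\mathbb C$.

A minimal Fano threefold of index $d$ has $(-K)^3=2nd^2$, where $(n,d)$ is $(2,4)$, $(3,3)$, $(5,2)$ or $(11,1)$. Its mirror, the *Landau–Ginzburg model of type $n$* (Definition 2.1), is a family of K3 surfaces with four nodal fibres. Given a Kähler form $\omega_Z$ on $Z$, let $\mathrm{FS}(Z,w,\omega_Z)$ be the derived category of the directed $A_\infty$ category of vanishing cycles, as in [Sei01, AKO].

**Theorem 1.1. HMS for minimal Fano threefolds.** (Theorem 4.8.) *Let $w\colon Z\to\mathbb C$ be a Landau–Ginzburg model of type $n=2,3,5$ or $11$, and let $\omega_Z$ be any Kähler form on $Z$. There is a smooth Fano threefold $V$ over $\Lambda$, of type $\mathbb P^3$, $Q$, $V_5$ or $V_{22}$ respectively, and an $A_\infty$ equivalence*
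$$\mathrm{FS}(Z,w,\omega_Z)\simeq D^b(V).$$

The first three families each have a single member, while $V_{22}$ has six moduli.

**Theorem 1.2. Anticanonical divisors and moduli.** (Propositions 4.6 and 4.9.) *For a dense set of rational Kähler classes, the Hacking–Keating mirror of the fibre of $w$ is an anticanonical divisor in $V$. For $n=11$, the resulting threefolds are Zariski dense in the moduli of $V_{22}$.*

For $n=11$ we do not compute the map $[\omega_Z]\mapsto V$, nor claim that it is surjective.

### 1.3. Context on mirror symmetry for Fano varieties

Auroux, Katzarkov and Orlov proved the conjecture for del Pezzo surfaces by counting polygons in an elliptic fibre [AKO]. For $\mathbb P^3$ and its open mirror $(\mathbb C^*)^3$, see the toric results of Abouzaid [Abo] and Futaki–Ueda [FU].

The main new cases here are $V_5$ and $V_{22}$, which are neither toric, homogeneous, nor complete intersections. To our knowledge, earlier results for them are numerical. Golyshev matched the intersection matrix of the vanishing cycles with the symmetrised Euler form of an exceptional collection [Gol08]. Golyshev and Zagier proved the Gamma conjecture [GZ], and Przyjalkowski compared singular fibres with lengths of exceptional collections [Prz26]. Theorem 1.1 is the categorical counterpart of Golyshev's result.

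Hacking and Keating [HK] treat closed K3 surfaces with integral Kähler class. We take two ideas from their paper. The first is that Lagrangian sections of an SYZ fibration, being mirror to line bundles, are enough to control the whole comparison. The second is to identify a category defined by Floer theory by ruling out noncommutative deformations, without computing its structure constants.

### 1.4. Overview of the proof

**(A)** *Special Lagrangian vanishing cycles.* The base of $w$ is uniformised by the upper half plane, with an ideal quadrilateral as fundamental domain. Vanishing cycles along geodesics have special Lagrangian representatives. Convexity of the quadrilateral forces the directed category to be an algebra concentrated in degree zero. The index estimates are those of Thomas and Yau [TY]; compare also [SV].

**(B)** *Reconstruction.* Iterating the Serre functor on one exceptional object gives a graded ring $R$. We show that if $R$ is commutative, then $\operatorname{Proj}R$ is the required smooth threefold. This step draws on helices [BP], higher preprojective algebras [Min, HIO], Seidel's bimodule triangle [Sei12] and the mirror coordinate rings of [Zas].

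**(C)** *Commutativity for a dense set of classes.* Using [HK], we show that $R$ is a one-parameter deformation of the coordinate ring of a polarised K3 surface, much as in [ATV] one dimension lower. A noncommutative deformation would give a Poisson bracket of negative weight, and there is none.

**(D)** *Arbitrary Kähler classes.* Commutativity extends to all classes by Fukaya's analytic continuation trick [Fuk].

### Organisation of the paper

Steps (A) and (B) occupy Sections 2 and 3. Section 4 carries out (C) and (D).

## 2. Vanishing cycles

### 2.1. Preliminaries

For a Kähler K3 surface $(X,\omega)$ with holomorphic volume form $\Omega$, let $\mathcal F(X,\omega)$ be its split-closed triangulated Fukaya category over $\Lambda$ [Sei15, §8], [SS]. A grading of a Lagrangian $K$ is a function $\alpha$ such that $e^{-i\pi\alpha}\Omega|_K$ is real. It orients $K$, and $K[1]$ has grading $\alpha-1$. We use the following standard facts [Sei00, Sei08, Sei15].

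* **(F1)** A transverse intersection point of $K_0$ and $K_1$ has degree $\alpha_1-\alpha_0+2-c_1-c_2$, where $\pi c_1,\pi c_2\in(0,\pi)$ are the angles from $K_0$ to $K_1$. Floer cohomology satisfies Poincaré duality and has Euler characteristic $-[K_0]\cdot[K_1]$.
* **(F2)** A graded Lagrangian sphere defines a spherical object, independent of auxiliary choices and invariant under Lagrangian isotopy.
* **(F3)** The graded Dehn twist $\tau_L$ acts on objects as the spherical twist: $\tau_LK\cong T_LK:=\operatorname{Cone}(HF^*(L,K)\otimes L\to K)$. See [Sei15, §9], and [Oh, SS] for irrational forms.
* **(F4)** Grade the fibres of a Lefschetz fibration using a volume form on the total space. The anticlockwise monodromy around a vanishing path is then the graded Dehn twist in its vanishing cycle. For a distinguished basis ordered clockwise, the total monodromy is $\tau_{L_1}\cdots\tau_{L_m}$.

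### 2.2. The Landau–Ginzburg models

Write the K3 lattice as $\mathsf H=U\oplus\mathsf H'$, with vectors $(r,D,c)$ of square $D^2-2rc$, where $D\in\mathsf H'$. A *root* is a vector of square $-2$. Fix a primitive $h\in\mathsf H'$ with $h^2=2n$, and put
$$\mathsf T=U\oplus\mathbb Zh,\qquad \mathsf M=\mathsf T^\perp,\qquad \Omega_z=(1,zh,nz^2)\quad(z\in\mathbb H).$$
A root $\delta=(r,D,c)$ with $r\ne0$ satisfies
$$\Omega_z\cdot\delta=-\frac{(D-rzh)^2+2}{2r}.\tag{1}$$
For a root $\delta_p=(r,ah,c)\in\mathsf T$ with $r>0$, this becomes
$$\Omega_z\cdot\delta_p=-rn(z-p)(z-\bar p),\qquad p=\frac ar+\frac{i}{r\sqrt n}.\tag{2}$$
The reflection in $\delta_p$ sends $\Omega_z$ to $-\iota_p'(z)^{-1}\Omega_{\iota_p(z)}$, where
$$\iota_p(z)=\frac ar-\frac1{nr^2(z-a/r)}$$
is the half-turn about $p$.

Define points $p_1,\dots,p_4$, and an ideal quadrilateral $P$ with one vertex at $\infty$, as follows.

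| Family | $n$ | $d$ | $(r,a)$ for $p_1,p_2,p_3,p_4$ | Other vertices of $P$ |
|---|---|---|---|---|
| $\mathbb P^3$ | 2 | 4 | $(1,3),(1,2),(1,1),(1,0)$ | $3,\ 3/2,\ 0$ |
| $Q$ | 3 | 3 | $(1,2),(1,1),(2,1),(1,0)$ | $2,\ 2/3,\ 0$ |
| $V_5$ | 5 | 2 | $(2,3),(1,1),(2,1),(1,0)$ | $3/2,\ 3/5,\ 0$ |
| $V_{22}$ | 11 | 1 | $(3,2),(2,1),(3,1),(1,0)$ | $2/3,\ 4/11,\ 0$ |

Direct substitution shows that each side of $P$ contains one $p_i$, and that
$$\iota_{p_1}\iota_{p_2}\iota_{p_3}\iota_{p_4}(z)=z+d.$$
By Poincaré's polygon theorem, $P$ is a fundamental domain for the group $W$ generated by the four half-turns, and $\mathbb H/W\cong\mathbb C$. Let $\mathcal R$ be the union of the orbits of the $p_i$. It is closed and discrete, meets $P$ only in the $p_i$, and lies in $\{\operatorname{Im}z<1\}$ by (2).

**Definition 2.1.** A *Landau–Ginzburg model of type $n$* is a complex threefold $Z$ with a holomorphic volume form $\Omega_Z$ and a proper holomorphic map $w\colon Z\to\mathbb H/W=\mathbb C$, such that:

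1. $w$ has exactly four critical points, one over each $p_i$, and they are nondegenerate;
2. its pullback to $\mathbb H\setminus\mathcal R$ is a family of marked K3 surfaces $X_z$ with periods $\Omega_z$, and each $\iota_p$ acts on the marking by the reflection in $\delta_p$.

The Calabi–Yau compactifications of the usual Laurent polynomial mirrors have this form. See [Gol07, Gol08] for the period map, [Prz18, Theorem 5.25] and [DHNT, §2] for the lattices and monodromy, and [Prz26] for the singular fibres. We use only the two properties above.

Fix a Kähler form $\omega_Z$. Its class $\omega$ on the fibres is monodromy invariant, so $\omega\in\mathsf M_{\mathbb R}$.

**Lemma 2.2.**

1. *For $p\in\mathcal R$, the only roots orthogonal to $\Omega_p$ and $\omega$ are $\pm\delta_p$. No root of $\mathsf M$ is orthogonal to $\omega$.*
2. *Let $\omega'\in\mathsf M_{\mathbb R}$ have positive square and be orthogonal to no root of $\mathsf M$. If $\operatorname{Im}z>1$, every root $\delta=(r,D,c)$ orthogonal to $\omega'$ and $\operatorname{Im}\Omega_z$ satisfies $r\,\Omega_z\cdot\delta>0$.*

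*Proof.* (1) The pullback of $Z$ to a disc about $p$ has a small resolution. Its central fibre is the minimal resolution of the nodal K3 surface, and has period $\Omega_p$. A root orthogonal to $\Omega_p$ is effective up to sign, and $\omega$ is positive on every curve except the exceptional one. This proves the first claim, which implies the second.

(2) Write $z=x+it$. The vector $D-rxh$ is orthogonal to $h$ and $\omega'$. If $r=0$, it is a root of $\mathsf M$, which is excluded. Since $\mathsf H'$ has signature $(2,18)$, we have $(D-rxh)^2\le0$. So (1) gives $2r\,\Omega_z\cdot\delta\ge2nr^2t^2-2>0$. ∎

We also write $\Omega_z$ for the volume form on $X_z$ in that class. Then $\Omega_Z/dw=g(z)\Omega_z$ for a holomorphic function $g$. The small resolutions show that $g$ extends to $\mathbb H$ without zeros.

**Lemma 2.3.** *A continuous argument of $g$ satisfies $\arg g(z-d)=\arg g(z)-2\pi$.*

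*Proof.* Invariance of $\Omega_Z/dw$ gives $g(\iota_pz)\iota_p'(z)=-g(z)$. So $g^2dz^2$ descends to a quadratic differential $\varphi(w)dw^2$ with four simple poles and no zeros. A horizontal path from $z$ to $z-d$, high in $\mathbb H$, covers a large anticlockwise loop. Along it, $\varphi$ has winding number $-4$ and $dw/dz$ has winding number $1$. Hence $g^2=\varphi\cdot(dw/dz)^2$ has winding number $-2$. ∎

### 2.3. Special Lagrangian representatives

Give each $X_z$ the Ricci-flat Kähler form in the class $\omega$, also denoted $\omega$. By Moser's theorem, this does not change parallel transport or monodromy up to Hamiltonian isotopy.

We recall hyperkähler rotation. If $x+iy$ is a multiple of $\Omega_z$ with $x^2=y^2=\omega^2$, there is a complex structure on $X_z$ with Kähler form $x$ and holomorphic form $y+i\omega$. Its smooth curves are exactly the special Lagrangians calibrated by $x$.

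Call $z\ne p$ *visible* from $p\in\mathcal R$ if the geodesic segment $(p,z]$ misses $\mathcal R$. This is an open condition on $z$.

**Lemma 2.4.** *If $z$ is visible from $p$, then $\delta_p$ is represented by a unique special Lagrangian sphere $S_p(z)\subset X_z$. It varies smoothly with $z$. In $\mathcal F(X_z,\omega)$ it is isomorphic, up to shift, to the vanishing cycle along the geodesic from $z$ to $p$.*

*Proof.* The geodesic consists of the points $z'$ for which the plane $\langle\operatorname{Re}\Omega_{z'},\operatorname{Im}\Omega_{z'}\rangle$ contains a fixed vector $y\in\mathsf T_{\mathbb R}$. Here $y\cdot\delta_p=0$, and we normalise $y^2=\omega^2$. A multiple of $\Omega_{z'}$ has the form $x_{z'}+iy$. Choose the sign of $y$ so that $x_{z'}\cdot\delta_p>0$ on $(p,z]$.

The rotated surfaces all have period $y+i\omega$. Their Kähler classes $x_{z'}$ are orthogonal to no root of the common Picard lattice, so they lie in one Weyl chamber. This chamber is the Kähler cone of each rotated surface [Huy16, Chapter 8].

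The class $\delta_p$ is effective. If it were not the class of a smooth rational curve, it would have a component $\delta'\ne\delta_p$ of square $-2$, with $0<x_{z'}\cdot\delta'\le x_{z'}\cdot\delta_p$ on $(p,z]$. Letting $z'\to p$ contradicts Lemma 2.2(1). This proves existence and uniqueness. The curve varies smoothly because its line bundle has $h^0=1$ throughout the family.

For the last claim we may take $z$ close to $p$, by (F2). Follow $S=S_p(z)$ along the anticlockwise half circle from $z$ to $\iota_pz$. By uniqueness, the deck transformation returns it to the same submanifold. Its phase with respect to $\Omega_Z/dw$ is the argument of $g(z)\Omega_z\cdot\delta_p$, which has a simple zero at $p$. So its grading increases by one.

If $L$ is the vanishing cycle, (F3) and (F4) now give a triangle
$$HF^*(L,S)\otimes L\to S\to S[-1].$$
The second map is zero, since $HF^{-1}(S,S)=0$. Thus $S$ is a summand of a sum of shifts of $L$. Both objects are spherical, so $S$ is a shift of $L$. ∎

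**Lemma 2.5.** *Let $K_0\ne K_1$ be connected special Lagrangians with constant gradings $\alpha_0,\alpha_1$, and put $\alpha=\alpha_1-\alpha_0$. Then $HF^*(K_0,K_1)$ lies in degrees $[\alpha,\alpha+2]$. If $\alpha\in\mathbb Z$, it lies in degree $\alpha+1$.*

*Proof.* The first claim follows from (F1) after an arbitrarily small perturbation.

If $\alpha\in\mathbb Z$, both surfaces are holomorphic for one rotated structure, so they meet in finitely many points. Near each, choose holomorphic Darboux coordinates with $K_0=\{v=0\}$ and $K_1=\{v=\psi(u)\}$. Move $K_1$ by a small generic translation in $v$, cutting off its Hamiltonian away from the point. All intersections are now transverse, and both surfaces are still holomorphic near them. By (F1), their degrees are integers in $(\alpha,\alpha+2)$. ∎

### 2.4. A helix of Lagrangian spheres

The region $\operatorname{int}P\cup\{\operatorname{Im}z>1\}$ is simply connected and misses $\mathcal R$. Parallel transport identifies the Fukaya categories of the fibres over it, graded by $\Omega_z$, with one category $\mathcal F$.

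Extend the $p_i$ to all $i\in\mathbb Z$ by $p_{i+4}=p_i-d$. Their real parts decrease strictly with $i$. The upward vertical ray from $p_i$ lies in a translate of $P$, so it is visible from $p_i$. Along this ray (2) is positive. Let $S_i\in\mathcal F$ be $S_{p_i}(z)$ with grading $0$, for $z$ high on the ray.

By convexity, every point of $P\setminus\mathcal R$ is visible from $p_1,\dots,p_4$. The geodesics to these points from a base point high in $P$ form a distinguished basis of vanishing paths, ordered clockwise. By Lemma 2.4, $S_1,\dots,S_4$ represent its vanishing cycles. Put
$$\Phi=(T_{S_1}T_{S_2}T_{S_3}T_{S_4})^{-1}[2].$$

**Proposition 2.6.**

1. *$\Phi S_i\cong S_{i+4}$ for all $i$.*
2. *$HF^m(S_i,S_j)=0$ for $m<0$ and all $i,j$.*
3. *For $1\le i<j\le4$, the group $HF^*(S_i,S_j)$ lies in degree $0$.*

*Proof.* (1) The total monodromy is transport from $z$ to $z-d$, followed by the deck transformation $z\mapsto z+d$. It takes the sphere attached to $p_i$ to the one attached to $p_i+d$. By Lemma 2.3 it lowers the grading by $2$. So $T_{S_1}\cdots T_{S_4}S_i\cong S_{i-4}[2]$, by (F3) and (F4).

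(2) The case $i=j$ is (F2). Otherwise, consider the horizontal segment at height $t$ joining the two vertical rays. As $t\to\infty$, geodesics from $p_i$ to this segment converge to the ray from $p_i$ in the region $\operatorname{Im}z\le1$. Once they leave that region they do not return. So for large $t$ the segment is visible from $p_i$, and likewise from $p_j$. Along it, $S_i$ and $S_j$ have special Lagrangian representatives whose gradings tend to $0$, by (2). Apply Lemma 2.5.

(3) The function (2) is a negative real number only on the downward vertical ray from $p$, which misses $\operatorname{int}P$. So on $\operatorname{int}P$ the grading $\alpha_i$ of $S_i$ lies in $(-1,1)$. It is positive to the left of $p_i$ and negative to the right.

Take $z$ on the open geodesic segment $(p_i,p_j)\subset\operatorname{int}P$. Then $\alpha_i\in(0,1)$ and $\alpha_j\in(-1,0)$. Both roots are orthogonal to the vector $y$ defining this geodesic, so $\alpha_j-\alpha_i$ is an integer. It must be $-1$, and Lemma 2.5 applies. ∎

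## 3. Reconstruction of the Fano threefold

### 3.1. The Serre functor

By Proposition 2.6(3), the directed category on $S_1,\dots,S_4$ is quasi-isomorphic to a finite dimensional algebra $A$. It has idempotents $e_i$, with $e_jAe_i=HF^0(S_i,S_j)$ for $i\le j$. Thus
$$\mathcal D:=\mathrm{FS}(Z,w,\omega_Z)\simeq D^b(\operatorname{mod}A),$$
where modules are right modules. There is an exact functor $\rho\colon\mathcal D\to\mathcal F$ with $\rho(e_iA)=S_i$.

The Serre functor of $\mathcal D$ is $-\otimes^L_AA^\vee$. Define $G(-1)=G\otimes^L_AA^\vee[-3]$, and write $G\mapsto G(k)$ for the powers of its inverse. The next lemma is essentially due to Seidel [Sei12].

**Lemma 3.1.** *There is a natural transformation $\eta_G\colon G(-1)\to G$ giving long exact sequences*
$$\cdots\to\operatorname{Hom}^m(G',G(-1))\xrightarrow{\eta}\operatorname{Hom}^m(G',G)\xrightarrow{\rho}HF^m(\rho G',\rho G)\to\cdots.\tag{3}$$
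*Moreover $\rho(G(1))\cong\Phi\rho(G)$, naturally in $G$.*

*Proof.* Work in a dg model, and put $S=S_1\oplus\dots\oplus S_4$. The right adjoint of $\rho$ is $\rho^!=\hom(S,-)$, and $\rho^!\rho$ is given by the $A$-bimodule $\hom(S,S)$. By Proposition 2.6(3) and Poincaré duality, its cohomology is $A$ in degree $0$ and $A^\vee$ in degree $2$. Truncation gives a triangle of functors $(-1)\to\mathrm{id}\to\rho^!\rho$, hence (3).

Expanding the four cones expresses $T_{S_1}\cdots T_{S_4}K$ as the cone of the evaluation map to $K$ from
$$\bigoplus_{i_1<\dots<i_k}\hom(S_{i_k},K)\otimes\hom(S_{i_{k-1}},S_{i_k})\otimes\dots\otimes\hom(S_{i_1},S_{i_2})\otimes S_{i_1}[k-1].$$
This is the reduced bar complex for $\rho\rho^!K$. So $T_{S_1}\cdots T_{S_4}=\operatorname{Cone}(\rho\rho^!\to\mathrm{id})$. The composite $\rho\to\rho\rho^!\rho\to\rho$ is the identity, and therefore
$$T_{S_1}\cdots T_{S_4}\,\rho G\cong\operatorname{Cone}(\rho G\to\rho\rho^!\rho G)[1]\cong\rho(G(-1))[2].\qquad∎$$

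Put $e=e_4$ and $E=eA$.

**Proposition 3.2.** *For every $k\ge0$, the complex $A(k)$ has cohomology only in degree $0$. The bimodule $\Theta=A(1)$ satisfies $\Theta=\Theta eA$.*

*Proof.* We have $A(1)=\operatorname{RHom}_{A\otimes A^{\mathrm{op}}}(A,A\otimes A)[3]$. The reduced bar resolution of $A$ over the span of the $e_i$ has length at most three. Its term of length three is a sum of copies of $Ae_4\otimes e_1A$. So $A$ has global dimension at most three, $A(1)$ lies in degrees $\le0$, and $H^0(A(1))$ is a quotient of a sum of copies of $Ae_1\otimes e_4A$.

It follows that every $A(k)$ with $k\ge0$ lies in degrees $\le0$. Now take $G'=A$ and $G=A(k)$ in (3). By Proposition 2.6(1) and (2), the map $H^m(A(k-1))\to H^m(A(k))$ is surjective for $m<0$. Induction gives the vanishing in negative degrees. The description of $H^0(A(1))$ gives $\Theta=\Theta eA$. ∎

Let $\Gamma=\bigoplus_{k\ge0}\Theta^{\otimes_Ak}$, so that $\Gamma_k=A(k)$. Define the graded ring
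$$R=e\Gamma e=\bigoplus_{k\ge0}\operatorname{Hom}(E,E(k)),$$
whose product is $ab=a(k)\circ b$ for $b\in R_k$. Since $\Theta=\Theta eA$, we have $\Gamma_ke=\Theta e\cdot R_{k-1}$ for $k\ge1$. Hence $R$ is generated by $R_1$, and $\Gamma e$ is a finitely generated right $R$-module.

For $k\ge1$, sequence (3) shows that $HF^*(S_4,S_{4k+4})$ lies in degree $0$, and gives an exact sequence
$$0\to R_{k-1}\xrightarrow{\eta}R_k\xrightarrow{\rho}HF^0(S_4,S_{4k+4})\to0.\tag{4}$$
As $[S_{4k+4}]=(1,-kdh,nk^2d^2+1)$, (F1) yields
$$\dim R_k=\dim R_{k-1}+nd^2k^2+2.\tag{5}$$

### 3.2. A criterion for mirror symmetry

**Proposition 3.3.** *Suppose that $R$ is commutative. Then $V=\operatorname{Proj}R$ is a smooth minimal Fano threefold with $-K_V=\mathcal O(1)$ and $(-K_V)^3=2nd^2$. Moreover $\mathcal D\simeq D^b(V)$.*

*Proof.* Define a dg functor $\Psi\colon\mathcal D\to D^b(V)$ by sheafifying
$$G\otimes_A^L\Gamma e=\bigoplus_{k\ge0}\operatorname{RHom}(E,G(k)).$$
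Then $\Psi E=\mathcal O_V$ and $\Psi(G(1))=\Psi G\otimes\mathcal O(1)$.

*Step 1: if $\Psi G$ lies in degrees $\le j$, so does $G(k)$ for $k\gg0$.* Suppose that $G(k)$ lies in degrees $\le t$ for all large $k$, with $t>j$. Then $H^t(G(k+1))=H^t(G(k))\otimes_A\Theta$. Since $\Theta=\Theta eA$, this module is generated by $H^t(G(k+1))e$. That space vanishes for large $k$, because $H^t(\Psi G)=0$. Descending induction on $t$ proves the claim.

By Proposition 3.2, for each $G$ there is a $b$ such that $G(k)$ lies in degrees $\ge-b$ for all $k\ge0$. In particular, $\Psi G=0$ implies $G=0$.

*Step 2: full faithfulness on twists of $E$.* Let $N=\dim R_1$. As $R$ is commutative, left multiplication by $R_1$ on $e\Gamma$ defines a Koszul complex of $A$-modules
$$0\to E\to E(1)^{\oplus N}\to\dots\to E(N)\to0.$$
Its image under $\Psi$ is exact, so it is exact by Step 1. Twisting and iterating, every $E(a)$ lies in the triangulated subcategory generated by the $E(-l)$ with $l\ge l_0$, for any $l_0$.

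Fix $G$. By Serre's theorem, the map
$$\operatorname{Hom}^*(G',G)\to\operatorname{Hom}^*(\Psi G',\Psi G)$$
is an isomorphism for $G'=E(-l)$ and $l\gg0$. It is therefore an isomorphism for every $G'$ in the thick subcategory $\mathcal D'$ generated by all the $E(a)$. Hence $\Psi$ identifies $\mathcal D'$ with $\operatorname{Perf}V$.

*Step 3: $\mathcal D'=\mathcal D$.* Given $G$, take $b$ as in Step 1. Truncating a locally free resolution gives a map from a perfect complex to $\Psi G$ whose cone lies in degrees $\le-b-4$. By Step 2, it lifts to a map $G'\to G$ with $G'\in\mathcal D'$. Let $C$ be its cone.

By Step 1, $C(k)$ lies in degrees $\le-b-4$ for large $k$. Since $A$ has global dimension at most three,
$$\operatorname{Hom}(G,C)=\operatorname{Hom}(G(k),C(k))=0.$$
So $G$ is a summand of $G'$.

*Step 4: identification of $V$.* Now $\operatorname{Perf}V$ has a full exceptional collection, so it is right admissible in $D^b(V)$. Its right orthogonal is zero. Thus $\operatorname{Perf}V=D^b(V)$ and $V$ is smooth. It is connected because $\operatorname{End}E=\Lambda$.

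The Serre functor is $-\otimes\mathcal O(-1)[3]$, so $V$ is a Fano threefold with $-K_V=\mathcal O(1)$. The collection has length four, so the total Betti number is four and $V$ is minimal. Finally, (5) gives $h^0(-K_V)=nd^2+3$. Riemann–Roch then gives $(-K_V)^3=2nd^2$. ∎

## 4. Deformation argument

### 4.1. An SYZ fibration on the fibre

Put $f=(0,0,-1)$ and $\mathsf N=\mathsf H'\cap\omega^\perp$. For $D\in\mathsf N$, let $v(D)=(1,D,D^2/2+1)$. This is a root with $v(D)\cdot f=1$.

**Lemma 4.1.** *For $\operatorname{Im}z=2$, there is a special Lagrangian torus fibration $\pi_z\colon X_z\to S^2$ with fibre class $f$. After rotation, it is an elliptic fibration with irreducible fibres. For each $D\in\mathsf N$ it has a Lagrangian section $K_D(z)$ of class $v(D)$. These vary smoothly with $z$, and $S_{4k+4}$ is represented by $K_{-kdh}(z)$. The degree of the intersection point of $S_{4k+4}$ with a smooth fibre is independent of $k$.*

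*Proof.* Rotate so that the Kähler form is $\operatorname{Re}\Omega_z$ and the holomorphic form is $\sigma=\operatorname{Im}\Omega_z+i\lambda\omega$, for the appropriate $\lambda>0$. The class $f$ is primitive, isotropic and of type $(1,1)$, and $f\cdot\operatorname{Re}\Omega_z=1$. By Lemma 2.2(2), it meets every effective root positively. So it defines an elliptic fibration with irreducible fibres.

To produce sections we use a standard twist of the complex structure [GW, Ver]. Let $\nu$ be an area form on the base with total area one, and set
$$\sigma'=\sigma-(\sigma\cdot v(D))\,\pi_z^*\nu.$$
This form is closed, with $\sigma'\wedge\sigma'=0$ and $\sigma'\wedge\bar\sigma'=\sigma\wedge\bar\sigma$. It defines a K3 structure for which $\pi_z$ is still holomorphic and $v(D)$ has type $(1,1)$.

By Riemann–Roch, $v(D)$ is effective. It has degree one on the irreducible fibres, so it is a section plus $m$ fibres. Its square is then $2m-2$, so $m=0$. The section is Lagrangian because $\operatorname{Im}\sigma'=\lambda\omega$. The fibrations and sections vary smoothly, as the relevant spaces of sections have constant dimension.

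For $D=-kdh$ and $\operatorname{Re}z=-kd$ we have $\sigma'=\sigma$. So at this point $K_D(z)$ is the special Lagrangian defining $S_{4k+4}$. Both it and the fibres have grading $0$, so their intersection has degree $1$. The degree stays constant as $z$ moves. ∎

Call $\omega$ *good* if it is rational and all singular fibres of $\pi_{2i}$ are nodal.

**Lemma 4.2.** *Let $\Delta\subset\mathbb C$ be a large closed disc. For all small $u\in\mathsf M_{\mathbb R}$ there is a Kähler form on $Z$ with fibre class $\omega+u$ which, over $\Delta$, differs from $\omega_Z$ by a form linear in $u$. The good classes are dense among these classes.*

*Proof.* Up to homotopy, $Z$ is a fibre with $3$-cells attached along the vanishing cycles. So every class in $\mathsf M$ extends to $Z$. Its image in $H^2(Z,\mathcal O)=H^0(\mathbb C,R^2w_*\mathcal O)$ vanishes, so it is represented by the curvature of a line bundle. Small linear combinations of these forms keep $\omega_Z$ Kähler over $\Delta$.

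For small $u$, no root of $\mathsf M$ is orthogonal to a class on the segment from $\omega$ to $\omega+u$. By Lemma 2.2(2), this segment crosses no wall of the Kähler cone of $X_z$ for $\operatorname{Im}z>1$. Thus $\omega+u$ is Kähler on every fibre outside $\Delta$. There we make the form fibrewise positive by adding $i\partial\bar\partial$ of local potentials, patched by a partition of unity on the base. Adding the pullback of a sufficiently positive form on the base makes it Kähler.

The elliptic K3 surface $\pi_{2i}$ has a section and period $h+i\sqrt{2n/\omega^2}\,\omega$. The period domain of elliptic K3 surfaces with section has the chart
$$\{h+i\xi:\xi\in\mathsf M_{\mathbb C},\ \xi^2=2n\},$$
and our periods fill an open subset of its real locus. Near them, a cuspidal fibre occurs only on a proper analytic subset. Such a subset is closed and nowhere dense in the real locus, which proves density. ∎

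### 4.2. The mirror of the fibre

We use the following form of Hacking and Keating's theorem.

**Theorem 4.3** ([HK, §3.2.1, Lemma 3.18, Theorem 4.2, Proposition 4.23]). *Let $Y_0$ be a type III K3 surface with split mixed Hodge structure. Let $B$ be its dual complex, with the integral affine structure with focus-focus singularities determined by toric models of its components. Let $(X,\omega)\to B$ be an almost toric fibration with a Lagrangian section.*

*There is a projective K3 surface $Y$ of Picard rank 19 over $\mathbb C((q))$, with semistable reduction $Y_0$, such that $\mathcal F(X,\omega)\simeq D^b(Y)$ over that field. Suitably graded Lagrangian sections correspond to line bundles, and every line bundle arises in this way.*

We extend scalars to $\Lambda$. The next lemma reverses the construction of $B$, following an idea of Engel [Eng].

**Lemma 4.4.** *If $\omega$ is good, then after rescaling $\omega$ the conclusion of Theorem 4.3 holds for $\pi=\pi_{2i}$.*

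*Proof.* The nodes of a holomorphic elliptic fibration are focus-focus points for $\omega$, so $\pi$ is almost toric. It has the section $K_0$.

Choose small disjoint discs about the critical values. Over each disc, any Lagrangian section is obtained from $K_0$ by the fibrewise flow of a closed, hence exact, one-form on the disc. Cutting off a primitive isotopes it, through Lagrangian sections, to agree with $K_0$ over the discs. Consequently, nodal slides [Sym] inside the discs do not change the Hamiltonian isotopy classes of sections. Nor do changes in the local models of the nodal fibres, by [HK, Lemma 3.18(ii)].

Rescaling $\omega$ only rescales the Novikov parameter, so assume that $\omega$ is integral. The fibrewise holonomy of a prequantum connection gives affine charts on the base, with transition maps in $SL_2(\mathbb Z)\ltimes\mathbb Z^2$. The invariant line at a node is a lattice line, since the holonomy around the vanishing circle is trivial there.

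Slide each node to a nearby rational point. Triangulate the base by rational triangles, so that each node is a vertex with an edge along its invariant line. After rescaling again, all vertices are integral. Subdivide into triangles of minimal lattice area.

Let $\xi_1,\dots,\xi_m$ be the primitive edge vectors at a vertex. Define integers $b_j$ by $\xi_{j-1}+\xi_{j+1}=-b_j\xi_j$, computed in the two triangles adjacent to the $j$th edge. At a regular vertex, these are the self-intersection numbers of the boundary curves of a smooth toric surface. At a node, cutting along the invariant edge shows that they are those of a toric surface blown up at one interior point of the corresponding boundary curve.

Consider an edge from $(0,0)$ to $(1,0)$ with opposite vertices $(a,1)$ and $(b,-1)$. The numbers at its two ends are $-a-b$ and $a+b-2$. Their sum is $-2$, which is the triple point formula. So the surfaces glue to a type III K3 surface $Y_0$, which we choose with split mixed Hodge structure. The affine sphere of $Y_0$ is our base, up to small nodal slides. ∎

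**Proposition 4.5.** *If $\omega$ is good, the equivalence $\mathcal F\simeq D^b(Y)$ can be chosen so that $S_4$ corresponds to $\mathcal O_Y$ and $\Phi$ corresponds to $-\otimes\mathcal L$, with $\mathcal L$ ample. There is an isometry $\operatorname{Pic}Y\cong\mathsf N$ taking $\mathcal L$ to $-dh$.*

*Proof.* After a shift and a twist, $S_4$ corresponds to $\mathcal O_Y$. Take a smooth fibre of $\pi$ over a lattice point. It has one-dimensional Floer cohomology with every section. So its mirror has one-dimensional total $\operatorname{Ext}$ from every line bundle, and by Serre vanishing it is a shifted skyscraper sheaf.

It follows that the graded section mirror to a line bundle $\mathcal M$ has class $v(D_{\mathcal M})$ for some $D_{\mathcal M}\in\mathsf N$. Comparing Euler characteristics gives
$$(D_{\mathcal M}-D_{\mathcal M'})^2=(c_1\mathcal M-c_1\mathcal M')^2.$$
Both lattices are nondegenerate of rank 19, so $\mathcal M\mapsto D_{\mathcal M}$ is a linear isometric embedding. It is surjective by Lemma 4.1. Let $\mathcal L$ correspond to $-dh$. By the last claim of Lemma 4.1, $S_{4k+4}$ corresponds to $\mathcal L^k$ with no shift.

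By §3.1, $\mathcal L$ is effective and $H^1(\mathcal L^2)=0$. Suppose that $\mathcal L\cdot C<0$ for an irreducible curve $C$. Then $C$ is a smooth rational fixed component of $|\mathcal L|$, so $H^2(\mathcal L^2(-C))=0$. Hence $H^1(\mathcal L^2)$ surjects onto $H^1(\mathcal L^2|_C)\ne0$, a contradiction. Thus $\mathcal L$ is nef, with square $2nd^2>0$. It is orthogonal to no root, by Lemma 2.2(1), so it is ample.

We have $\Phi(\mathcal L^k)\cong\mathcal L^{k+1}$ for all $k$. Skyscraper sheaves of points are exactly the objects $G$ with $\operatorname{RHom}(\mathcal L^k,G)=\Lambda$ for all $k$, so $\Phi$ permutes them. By [Huy06, Corollary 5.23], $\Phi\cong\mathcal L\otimes\gamma_*(-)$ for an automorphism $\gamma$ of $Y$. It preserves $\mathcal L$, so it has finite order.

On the Mukai lattice of $Y$, the functor $\Phi^{-1}$ acts as a product of four reflections. Their roots have the same Gram matrix as the $\delta_{p_i}$. Let $I$ be the rational span of these roots. The product is trivial on the radical of $I$ and on the quotient by $I$. On $I/\operatorname{rad}I\cong\mathsf T_{\mathbb Q}$ it is the unipotent map $\Omega_z\mapsto\Omega_{z+d}$. So $\Phi$ acts unipotently.

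Tensoring with $\mathcal L$ also acts unipotently and commutes with $\gamma_*$. Thus $\gamma_*$ is unipotent and of finite order, hence trivial. By the Torelli theorem, $\gamma=\mathrm{id}$. ∎

### 4.3. Ruling out noncommutative deformations

**Proposition 4.6.** *If $\omega$ is good, then $R$ is commutative, and $Y$ is an anticanonical divisor in $V=\operatorname{Proj}R$.*

*Proof.* By Lemma 3.1 and Proposition 4.5, the map $\rho$ in (4) is a surjective ring homomorphism
$$R\to\bar R:=\bigoplus_{k\ge0}H^0(Y,\mathcal L^k).$$
Let $s=\eta_{E(1)}\in R_1$. By naturality, $\eta_{E(k)}\circ a=as$ for $a\in R_{k-1}$. So right multiplication by $s$ is injective, and $\bar R=R/Rs$.

We claim that $s$ is central. By (3), the kernel of $\rho$ on $\operatorname{Hom}(E(k-1),E(k))$ is the line spanned by $\eta_{E(k)}$. It contains the nonzero morphism $s(k-1)$. Hence there is a scalar $\lambda_k$ with $as=\lambda_ksa$ for all $a\in R_{k-1}$. Taking $a=s^{k-1}$ gives $\lambda_k=1$.

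Suppose that $R$ is not commutative. Let $k\ge1$ be the largest integer such that every commutator lies in $s^kR$. Then
$$\{a,b\}=s^{-k}[a,b]\bmod s$$
is a nonzero antisymmetric biderivation of $\bar R$ of degree $-k$. It defines a nonzero bivector field of weight $-k$ on the punctured cone over $Y$.

Such a field is a section of $\wedge^2\mathcal E\otimes\mathcal L^{-k}$, where $0\to\mathcal O_Y\to\mathcal E\to T_Y\to0$ is the Atiyah extension of $\mathcal L$. This bundle is an extension of $\wedge^2T_Y\otimes\mathcal L^{-k}\cong\mathcal L^{-k}$ by $T_Y\otimes\mathcal L^{-k}$. Neither has sections, since $\mathcal L$ is effective and ample and $H^0(T_Y)=0$. This is a contradiction.

Finally, $Y=\{s=0\}$ is anticanonical by Proposition 3.3. ∎

### 4.4. Varying the Kähler class

**Proposition 4.7.** *The ring $R$ is commutative for every Kähler form $\omega_Z$.*

*Proof.* Let $L_1,\dots,L_4\subset X$ be the vanishing cycles of §2.4, graded to be isomorphic to the $S_i$. Perturb them to meet transversely with no triple points.

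The group $H_2(\bigcup L_i)$ is spanned by the $[L_i]$, which lie in $\mathsf T$. So a basis of $\mathsf M$ lifts to $H^2(X,\bigcup L_i;\mathbb Z)$. Represent the lifts by closed forms $\beta_1,\dots,\beta_{19}$ vanishing near the $L_i$, and put $\omega_u=\omega+\sum u_a\beta_a$.

Let $u$ range over a small cube $[-\epsilon,\epsilon]^{19}$. Moser's theorem identifies $(X,\omega_u)$ with the fibre for the Kähler form of Lemma 4.2. The $L_i$ are then Lagrangian isotopic to its vanishing cycles, since both families vary smoothly and agree at $u=0$. So the $L_i$ compute the algebra $A_u$ of that Kähler form.

Fix regular almost complex structures for computing the Floer differentials and products among the $L_i$. For small $\epsilon$ they tame every $\omega_u$, so the same polygons compute every $A_u$. A polygon $C$ has weight $q^{\omega(C)+u\cdot m(C)}$, where $m(C)=(\int_C\beta_a)_a\in\mathbb Z^{19}$.

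Let $\mathcal O$ be the integral domain of series
$$\sum_{m\in\mathbb Z^{19}}c_m\zeta^m,\qquad c_m\in\Lambda,\qquad \operatorname{val}(c_m)-\epsilon\textstyle\sum_a|m_a|\to\infty.$$
Give $C$ the weight $q^{\omega(C)}\zeta^{m(C)}$. By Gromov compactness for the forms at the vertices of the cube, the resulting counts lie in $\mathcal O$. We obtain Floer complexes and products over $\mathcal O$ which specialise at $\zeta=q^u$ to those of $\omega_u$.

A nonzero element of $\mathcal O$ has a unique term of least valuation at $q^u$ for an open dense set of $u$, and so does not vanish there. By Lemma 4.2, the points $q^u$ with $\omega+u$ good are therefore Zariski dense in $\operatorname{Spec}\mathcal O$. Call them *good points*.

At $\zeta=1$, the complexes $CF^*(L_i,L_j)$ with $i<j$ have cohomology only in degree $0$. On a Zariski neighbourhood of that point, their cohomology is therefore free, lies in degree $0$, and commutes with base change. This gives a family of directed algebras, whose fibre is $A$ at $\zeta=1$ and $A_u$ at each good point of the neighbourhood.

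Define $\Theta$ in this family as the cokernel of the last differential in the dual bar complex. Put $\mathbf R_1=e\Theta e$ and $\mathbf R_2=e(\Theta\otimes_A\Theta)e$. These finitely presented modules commute with base change. By (5), their fibres at $\zeta=1$ and at all good points have the same dimension. So the matrix of a presentation minimal at $\zeta=1$ vanishes at the good points, and is zero. Thus both modules are free near $\zeta=1$.

The commutator map $\wedge^2\mathbf R_1\to\mathbf R_2$ vanishes at the good points by Proposition 4.6. It therefore vanishes at $\zeta=1$. Since $R$ is generated by $R_1$, it is commutative. ∎

### 4.5. Conclusion of argument

**Theorem 4.8.** *For every Kähler form $\omega_Z$, the scheme $V=\operatorname{Proj}R$ is a smooth Fano threefold in the family attached to $n$, and $\mathrm{FS}(Z,w,\omega_Z)\simeq D^b(V)$.*

*Proof.* By Propositions 4.7 and 3.3, the equivalence holds and $V$ is a minimal Fano threefold of degree $2nd^2$. By Iskovskikh's classification [IP], the minimal Fano threefolds are $\mathbb P^3$, $Q$, $V_5$ and $V_{22}$. Their degrees $64$, $54$, $40$ and $22$ distinguish them. ∎

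**Proposition 4.9.** *For $n=11$, the threefolds attached to good classes lie in no proper closed substack, defined over $\mathbb C$, of the moduli of $V_{22}$.*

*Proof.* For good $\omega$, the pair $(Y,\mathcal L)$ is a $\Lambda$-point of the complex moduli space of K3 surfaces of degree 22. Its Zariski closure $C_\omega$ has positive dimension, because $Y$ has type III reduction.

The lattice $\operatorname{Pic}Y\cong\mathsf N$ has rank 19 and cyclic discriminant group. So its primitive embedding in $\mathsf H$ is unique up to isometry [Nik, Theorem 1.14.4]. It follows that $C_\omega$ is the irreducible curve of periods in $\mathsf N^\perp_{\mathbb C}=U_{\mathbb C}\oplus\mathbb C\omega$. In particular, it contains the point with period $(1,i\omega,-\omega^2/2)$.

As $\omega$ varies over good classes, these periods are dense in an open subset of a maximal totally real submanifold of the period domain. Hence the surfaces $Y$ are Zariski dense in the 19-dimensional moduli space.

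The moduli stack of $V_{22}$ is irreducible of dimension six [Muk], and $\dim|-K_V|=13$. A pair $(V,Y)$ has no infinitesimal automorphisms, since $H^0(T_Y)=0$ and $H^0(T_V(-Y))=H^0(\Omega_V^2)=0$. So the smooth anticanonical divisors of threefolds in a proper closed substack have at most $5+13=18$ moduli. This proves the claim. ∎
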